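\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ww}{\mathbf w}
\newcommand{\ff}{\mathbf f}
\newcommand{\bb}{\mathbf b}
\newcommand{\A}{\mathbf A}
\newcommand{\F}{\mathbf F}
\newcommand{\N}{\mathbf N}
\newcommand{\X}{\mathbf X}
\newcommand{\Y}{\mathbf Y}
\newcommand{\et}{\boldsymbol\eta}
\newcommand{\xx}{\boldsymbol\xi}
\newcommand{\om}{\boldsymbol\omega}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Existence theorems for the steady Navier--Stokes problem in arbitrary axially symmetric domains and in exterior domains with a finite rotation symmetry}
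\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the stationary Navier--Stokes system has a solution with finite Dirichlet integral in every axially symmetric open subset of $\R^3$, for all axially symmetric data of the energy class. Nothing is assumed about the regularity of the boundary, the number of its components or the size of the fluxes, and the solution obeys an estimate that is linear in the force. For exterior domains satisfying Hardy's inequality we also replace axial symmetry by invariance under a single rotation through the angle $2\pi/m$. Here $m$ has to exceed a threshold determined by the viscosity and by bounds for the domain and the data.
\end{abstract}

\section{Introduction}

The subject of this paper is the boundary value problem
\begin{equation}\label{NS}
\left\{\begin{array}{rcll}
-\nu\Delta\uu+(\uu\cdot\nabla)\uu+\nabla p&=&\ff&\text{in }\Omega,\\
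\dv\uu&=&0&\text{in }\Omega,\\
\uu&=&\mathbf a&\text{on }\partial\Omega,\\
\uu(x)&\to&\uu_0&\text{as }|x|\to\infty
\end{array}\right.
\end{equation}
for the velocity $\uu$ and the pressure $p$ of a fluid of viscosity $\nu>0$ in an open set $\Omega\subset\R^3$. The model case is the exterior of finitely many disjoint bodies with boundaries $\Gamma_1,\dots,\Gamma_N$. In that case the difficulty comes from the fluxes
\[
\mathcal F_i=\int_{\Gamma_i}\mathbf a\cdot\mathbf n\,dS,\qquad i=1,\dots,N,
\]
where the normal $\mathbf n$ points out of $\Omega$.

Leray \cite{Leray} constructed a solution with finite Dirichlet integral when all fluxes vanish, and Finn \cite{Finn} admitted small fluxes. See \cite{Galdi} for the classical theory, and \cite{FM,KY} for other sufficient conditions in bounded domains. The question whether the fluxes may be arbitrary is known as Leray's problem. Korobkov, Pileckas and Russo answered it for bounded plane and axially symmetric domains in \cite{KPR15}, and for exterior axially symmetric domains in \cite{KPR18}. The theorem of \cite{KPR18} requires axially symmetric data, finitely many boundary components, and
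\begin{equation}\label{old}
\partial\Omega\in C^2,\qquad \mathbf a\in W^{3/2,2}(\partial\Omega),\qquad \ff\in W^{1,2}(\Omega)\cap L^{6/5}(\Omega).
\end{equation}

For \emph{bounded} domains the hypotheses have since been relaxed. The monograph \cite{KPRbook} allows $\ff\in L^2$. Very recently Zhang \cite{Zhang} treated bounded plane and axially symmetric domains with finitely many Lipschitz boundary components, $\mathbf a\in W^{1/2,2}(\partial\Omega)$, and $\ff$ in the dual of the energy space. As for other symmetries, helical flows are studied in \cite{KLW}, and the note \cite{Pukh} concerns mirror symmetric flows in bounded domains of spherical layer type. For three-dimensional exterior domains with large fluxes we know of no result more general than \cite{KPR18}.

We improve that theorem in two directions. We remove every assumption on the boundary, and, in a large class of exterior domains, we replace the continuous symmetry group by a finite one. The statements require some notation.

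For an open set $\Omega$, let $J_0^\infty(\Omega)$ be the set of smooth solenoidal fields with compact support in $\Omega$. Let $H(\Omega)\subset L^6$ be its completion in the norm $\|\nabla\cdot\|_{L^2}$, and let $H^*(\Omega)$ be the dual space, with norm $\|\cdot\|_*$. Since $\partial\Omega$ is arbitrary, we prescribe the boundary value $\mathbf a$ as that of $\uu_0+\A$, where
\begin{equation}\label{A}
\A\in W^{1,2}(\R^3),\qquad \dv\A=0\ \text{ in }\Omega .
\end{equation}
A \emph{weak solution} of \eqref{NS} is a field $\uu=\uu_0+\A+\ww$ with $\ww\in H(\Omega)$ such that
\begin{equation}\label{weak}
\nu\int_\Omega\nabla\uu:\nabla\et\,dx+\int_\Omega(\uu\cdot\nabla)\uu\cdot\et\,dx=\langle\ff,\et\rangle
\qquad\forall\et\in J_0^\infty(\Omega).
\end{equation}

Let $(r,\vartheta,z)$ be cylindrical coordinates, and let $\mathcal R_\alpha$ be the rotation through the angle $\alpha$ about the $z$-axis. It acts on vector fields by $\vv\mapsto\mathcal R_\alpha\circ\vv\circ\mathcal R_{-\alpha}$ and on functionals by duality. A set, a field or a functional is \emph{axially symmetric} if it is invariant under all $\mathcal R_\alpha$. It has \emph{no swirl} if it is also invariant under reflections in the planes containing the axis. It is \emph{$m$-symmetric} if it is invariant under $\mathcal R_{2\pi/m}$. The vector $\uu_0$ is always parallel to the $z$-axis.

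\begin{theo}\label{T1}
Let $\Omega\subset\R^3$ be an arbitrary axially symmetric open set. Let the field $\A$ in \eqref{A} and the force $\ff\in H^*(\Omega)$ be axially symmetric. Then \eqref{NS} has an axially symmetric weak solution such that
\begin{equation}\label{est}
\|\nabla\uu\|_{L^2(\Omega)}\le C\,(1+\|\ff\|_*),
\end{equation}
where $C=C(\nu,\Omega,\A,\uu_0)$ does not depend on $\ff$. If $\A$ and $\ff$ have no swirl, the solution can be chosen with no swirl. Moreover, \eqref{est} holds for every axially symmetric weak solution that satisfies the energy inequality \eqref{EI} with $\lambda=1$.
\end{theo}

\begin{theo}\label{T2}
For all $\nu>0$ and $M\ge1$ there is a constant $C=C(\nu,M)$ with the following property. Let $\Omega\subset\R^3$ be an open set whose complement is nonempty and lies in $\{|x|\le M\}$, and assume that
\begin{equation}\label{Hardy}
\int_\Omega\frac{\varphi^2}{\dist(x,\partial\Omega)^2}\,dx\le M\int_\Omega|\nabla\varphi|^2dx\qquad\forall\varphi\in C_0^\infty(\Omega).
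\end{equation}
Let $\ff\in H^*(\Omega)$, let $\A$ satisfy \eqref{A}, and let
\begin{equation}\label{size}
|\uu_0|+\|\A\|_{W^{1,2}(\R^3)}\le M,\qquad |\A(x)|\le M|x|^{-2}\ \text{ for }|x|>M .
\end{equation}
If $\Omega$, $\A$ and $\ff$ are $m$-symmetric for some integer
\[
m\ge C\,(1+\|\ff\|_*)^2,
\]
then \eqref{NS} has an $m$-symmetric weak solution satisfying \eqref{est}.
\end{theo}

\begin{rem}
In an exterior Lipschitz domain every $\mathbf a\in W^{1/2,2}(\partial\Omega)$, whatever its fluxes, is the trace of some $\uu_0+\A$ (Lemma \ref{ext}). Also $L^{6/5}(\Omega)\subset H^*(\Omega)$. Thus Theorem \ref{T1} contains the theorem of \cite{KPR18}. In the same way it contains the three-dimensional existence theorems of \cite{KPR15,Zhang}. It also applies to domains with cusps, fractal or unbounded boundaries, or infinitely many boundary components.
\end{rem}

\begin{rem}
Inequality \eqref{Hardy} holds, with some constant, in every exterior Lipschitz domain, and it is preserved by bi-Lipschitz maps. Here is an example for Theorem \ref{T2}. Take an exterior axially symmetric Lipschitz domain $\Omega^0$. Let $\A^0$ be the gradient of the Newtonian potential of a smooth axially symmetric density supported inside the bodies, so that its fluxes are arbitrary. Put $h_m=\rho(r,z)\cos m\vartheta$, where $\rho\not\equiv0$ is smooth with compact support in $\{r>0\}$. Let $\Omega$ be the image of $\Omega^0$ under $x\mapsto x+m^{-1}h_m\mathbf e_z$, and let $\A=\A^0+m^{-2}\curl(h_m\mathbf e_z)$. For large $m$, conditions \eqref{A}, \eqref{Hardy} and \eqref{size} hold with $M$ independent of $m$. Neither the slope of the $m$ ribs on the bodies nor the $W^{1,2}$-distance from $\A$ to the axially symmetric fields needs to be small.
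\end{rem}

The constants $C$ come from a compactness argument and are not explicit. We do not settle Leray's problem without symmetry, or for a fixed $m$ and data of unrestricted size.

The proof starts from Leray's contradiction argument (Section \ref{sLeray}), which produces a solution $\vv$ of the Euler equations. The papers \cite{KPR15,KPR18,Zhang} then study level sets of the total head pressures of the \emph{viscous} approximations. This needs pressure estimates up to the boundary, and it is there that assumptions such as \eqref{old} are used. We never introduce the viscous pressure. We test the equations with the velocity multiplied by a weight that is constant on the streamlines of its rotational average (Section \ref{sContr}). Up to a small correction this is an admissible test field in any domain, and the cubic term disappears. In Section \ref{sEuler} we show that the total head pressure $\Phi$ of the \emph{limit} flow can be approximated by such weights. The outcome is an integral inequality for $\Phi$, which forces $\Phi=0$ by the lemma in the Appendix.

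Several ingredients are borrowed. The use of Bernoulli's law for Sobolev solutions and of the Morse--Sard theorem of \cite{BKK} comes from \cite{Kor,KPR15,KPR18}. Our inequality \eqref{key} is an integrated counterpart, for the limit flow, of the key level set estimate of \cite{KPR15,KPR18}. Extracting information about an inviscid limit by integration over closed streamlines is the Prandtl--Batchelor idea \cite{Bat}. Disintegration along level sets of a stream function, as in Section \ref{sEuler}, is familiar from the theory of the plane continuity equation \cite{ABC}.

\section{Notation and preliminary results}

We write $B_R=\{|x|<R\}$, $B_\infty=\R^3$, and $\|\cdot\|_q$ for the norm of $L^q(\R^3)$. Integrals in $dx$ are over $\R^3$ unless a set is indicated. For $1<q<3$, $D_0^{1,q}(\Omega)$ is the completion of $C_0^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_q$. Elements of $D_0^{1,q}(\Omega)$ and $H(\Omega)$ are extended by zero. Thus $D_0^{1,2}(\Omega)\subset L^6(\R^3)$ and $D_0^{1,3/2}(\Omega)\subset L^3(\R^3)$. Recall that
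\[
\int\nabla\ww:\nabla\et\,dx=\int\curl\ww\cdot\curl\et\,dx\qquad\text{for }\ww,\et\in H(\R^3).
\]
Axially symmetric sets and functions are identified with sets and functions in the half-plane $P_+=\{(r,z):r>0\}$. For an axially symmetric open set $\Omega$, the corresponding open subset of $P_+$ is denoted by $\D$. Finally, $\Ha$ is the one-dimensional Hausdorff measure and $1_E$ is the indicator function of $E$.

\subsection{Solenoidal extensions and corrections}

We use Bogovskii's theorem \cite[Section III.3]{Galdi}: for a bounded Lipschitz domain $G$, the divergence has a bounded linear right inverse from $\{h\in L^2(G):\int_Gh=0\}$ to $W_0^{1,2}(G)$.

\begin{lem}\label{ext}
Let $\Omega$ be an exterior Lipschitz domain with $\R^3\setminus\Omega\subset B_R$, and let $\mathbf a\in W^{1/2,2}(\partial\Omega)$. Then there is a field $\A$ satisfying \eqref{A}, with trace $\mathbf a-\uu_0$, which equals $\boldsymbol\sigma=-\frac{x}{4\pi|x|^3}\sum_i\mathcal F_i$ outside $B_R$. If $\Omega$ and $\mathbf a$ have one of the three symmetries defined above, $\A$ can be chosen with that symmetry.
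\end{lem}

\begin{proof}
The data $\mathbf a-\uu_0$ on $\partial\Omega$ and $\boldsymbol\sigma$ on $\partial B_R$ have zero total flux. By the trace theorem and Bogovskii's theorem, they have a solenoidal $W^{1,2}$-extension to $\Omega\cap B_R$. Continue it by $\boldsymbol\sigma$ outside $B_R$ and by any $W^{1,2}$-extension into the bodies. Then average over the symmetry group.
\end{proof}

\begin{lem}\label{corr}
Let $K$ be a compact subset of an open set $\Omega\subset\R^3$. There are a compact set $K'\subset\Omega$ and numbers $c,R>0$ with the following property. Let $\Omega'\supset K'$ be open, let $\ww\in H(\Omega')$, and let $\theta\in W^{1,6}(\R^3)$ satisfy $\supp\nabla\theta\subset K$. Then there is $\xx\in W^{1,2}(\R^3)$, supported in $K'$, such that
\[
\theta\ww-\xx\in H(\Omega'\cap B_R),\qquad \|\nabla\xx\|_2\le c\,\|\ww\cdot\nabla\theta\|_2 .
\]
\end{lem}

\begin{proof}
Choose finitely many bounded smooth domains $G_i$ with disjoint closures such that $K\subset\bigcup G_i$ and $K':=\bigcup\overline G_i\subset\Omega$. Take $R$ with $K'\subset B_R$. Then $\theta$ is bounded and $\supp\theta\subset B_R$.

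Since $\nabla\theta$ vanishes near $\partial G_i$, the field $1_{G_i}\nabla\theta$ is curl free in $\R^3$, hence a gradient. So $\int_{G_i}\ww\cdot\nabla\theta\,dx=0$ for $\ww\in J_0^\infty(\R^3)$, and by density for $\ww\in H(\R^3)$. In each $G_i$ let $\xx$ be Bogovskii's solution of $\dv\xx=\ww\cdot\nabla\theta$, and put $\xx=0$ elsewhere. The stated estimate follows.

The linear map $\ww\mapsto\theta\ww-\xx$ is continuous from $H(\R^3)$ to $W^{1,2}(\R^3)$, and its values are solenoidal. For $\ww\in J_0^\infty(\Omega')$ the value has compact support in $\Omega'\cap B_R$, so it lies in $H(\Omega'\cap B_R)$ by mollification. The general case follows by density.
\end{proof}

\subsection{Rotational averages and stream functions}

Denote by $\overline\ww$ the average of a field $\ww$ over all rotations $\mathcal R_\alpha$. Its cylindrical components are the $\vartheta$-means of those of $\ww$. The map $\ww\mapsto\overline\ww$ is an orthogonal projection in $D_0^{1,2}(\R^3)$ and preserves $H(\R^3)$.

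\begin{lem}\label{aver}
If $\ww\in H(\R^3)$ is $m$-symmetric, then
\[
\|\ww-\overline\ww\|_{L^3(B_R)}\le c\,(R/m)^{1/2}\|\nabla\ww\|_2
\]
for all $R>0$, with an absolute constant $c$.
\end{lem}

\begin{proof}
The cylindrical components of $\ww$ have period $2\pi/m$ in $\vartheta$, and their $\vartheta$-derivatives are bounded by $r|\nabla\ww|+|\ww|$. The inequalities of Wirtinger, H\"older and Sobolev give $\|\ww-\overline\ww\|_{L^2(B_R)}\le cRm^{-1}\|\nabla\ww\|_2$. Now interpolate with $\|\ww-\overline\ww\|_6\le c\|\nabla\ww\|_2$.
\end{proof}

For an axially symmetric $\vv\in J_0^\infty(\R^3)$ put $\psi(r,z)=\int_0^r\rho\,v_z(\rho,z)\,d\rho$. Then
\begin{equation}\label{psi}
\partial_r\psi=rv_z,\qquad\partial_z\psi=-rv_r,\qquad|\psi(r,z)|\le c\,r^{3/2}\|\nabla\vv\|_2 .
\end{equation}
The last bound follows from H\"older's inequality on the disc of radius $r$, because the integral of $|\vv|^4$ over a horizontal plane is at most $4\|\vv\|_6^3\|\nabla\vv\|_2$.

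By density, every axially symmetric $\vv\in H(\R^3)$ has a continuous \emph{stream function} $\psi$ satisfying \eqref{psi}. The map $\vv\mapsto\psi$ is linear and bounded into $W^{2,2}(Q)$ for each rectangle $Q\Subset P_+$. By compact embedding in the plane,
\begin{equation}\label{psiconv}
\vv_k\rightharpoonup\vv\text{ in }H(\R^3)\ \Longrightarrow\ \psi_k\to\psi\text{ in }W^{1,6}(Q)\text{ and in }C(\overline Q).
\end{equation}

\subsection{The Morse--Sard and Luzin properties of stream functions}

Assertion (i) below is from \cite{Dor}, and the others are from \cite{BKK}. See also \cite[Section 2]{KPR18}.

\begin{theo}\label{MS}
Let $Q\subset\R^2$ be an open rectangle and let $\psi\in W^{2,1}(Q)$ be continuous. Then:
\begin{enumerate}
\item[(i)] outside an $\Ha$-null set $A_\psi$ the function $\psi$ is differentiable, and its classical gradient is the limit of the means of its weak gradient over shrinking discs;
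\item[(ii)] $\psi$ maps $\Ha$-null sets to null sets of $\R$;
\item[(iii)] the set $\psi(\{x\in Q\setminus A_\psi:\nabla\psi(x)=0\})$ is null;
\item[(iv)] for almost every $s$, the set $\psi^{-1}(s)$ is a finite disjoint union of $C^1$-curves, each of which is a cycle (a curve homeomorphic to a circle) or a simple arc with endpoints on $\partial Q$.
\end{enumerate}
\end{theo}

We also need the coarea formula \cite{MSZ}. For a continuous $\psi\in W^{1,1}_{\rm loc}(P_+)$ and a Borel function $h$,
\begin{equation}\label{coarea}
\int_{P_+}h\,|\nabla\psi|\,dr\,dz=\int_\R ds\int_{\psi^{-1}(s)}h\,d\Ha,
\end{equation}
provided $h\ge0$ or $h|\nabla\psi|$ is integrable.

\begin{lem}\label{levels}
Let $\Omega$ be an axially symmetric open set, and let $\vv\in H(\R^3)\cap D_0^{1,2}(\Omega)$ be axially symmetric, with stream function $\psi$. There is a Borel null set $\Sigma\subset\R$ such that for every $s\notin\Sigma$:
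\begin{enumerate}
\item[(i)] $\psi^{-1}(s)\subset\D$, and at each point of $\psi^{-1}(s)$ the function $\psi$ is differentiable with $\nabla\psi\neq0$;
\item[(ii)] $\psi^{-1}(s)$ is a one-dimensional $C^1$-submanifold of $P_+$ without boundary, and each of its components is a cycle or is unbounded.
\end{enumerate}
\end{lem}

\begin{proof}
By averaging, $\vv$ is a limit in $D_0^{1,2}(\Omega)$ of axially symmetric fields from $C_0^\infty(\Omega)$. Hence $\nabla\psi$ is a limit in $W^{1,2}_{\rm loc}(P_+)$ of smooth fields that vanish on $P_+\setminus\D$. A subsequence converges to the precise representative of $\nabla\psi$ outside a set of zero $\frac32$-capacity, and such a set is $\Ha$-null \cite[Sections 4.7, 4.8]{EG}. So the classical gradient of $\psi$ vanishes $\Ha$-almost everywhere on $P_+\setminus\D$.

Apply Theorem \ref{MS} to a sequence of rectangles exhausting $P_+$. By its parts (ii) and (iii), the set $\psi(P_+\setminus\D)$ is null. Let $\Sigma$ contain this set, the value $0$, the images of the sets $A_\psi$, and the exceptional values in parts (iii) and (iv). Only the last assertion of the lemma remains to be checked. For $s\ne0$ the set $\psi^{-1}(s)$ stays at a positive distance from the axis by \eqref{psi}, so it is closed in $\R^2$. A bounded component is therefore compact, and so it is a cycle.
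\end{proof}

Since these submanifolds are closed, a compact set meets only finitely many of their components. Also, each cycle has a neighborhood whose closure meets no other component.

\section{Leray's contradiction argument}\label{sLeray}

Substitute $\uu=\uu_0+\A+\ww$ into \eqref{weak} and use the identity
\[
(\X\cdot\nabla)\Y+(\Y\cdot\nabla)\X=\nabla(\X\cdot\Y)-\X\times\curl\Y-\Y\times\curl\X .
\]
Then \eqref{weak} becomes the case $\lambda=1$, $\Omega'=\Omega$ of
\begin{equation}\label{P}
\nu\int\curl\ww\cdot\curl\et\,dx=\lambda\int\N(\ww)\cdot\et\,dx+\lambda\langle\F,\et\rangle
\qquad\forall\et\in J_0^\infty(\Omega'),
\end{equation}
where
\begin{align*}
\N(\ww)&=(\uu_0+\A+\ww)\times\curl\ww+\ww\times\curl\A,\\
\langle\F,\et\rangle&=\langle\ff,\et\rangle-\nu\int\nabla\A:\nabla\et\,dx+\int\big((\uu_0+\A)\cdot\nabla\big)\et\cdot\A\,dx .
\end{align*}
We have
\begin{equation}\label{F}
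\|\F\|_*\le\|\ff\|_*+\nu\|\nabla\A\|_2+|\uu_0|\,\|\A\|_2+\|\A\|_4^2
\end{equation}
and, pointwise,
\begin{equation}\label{Nw}
\N(\ww)\cdot\ww=-(\uu_0+\A)\cdot(\ww\times\curl\ww).
\end{equation}
Since $\N(\ww)\in L^{3/2}_{\rm loc}(\R^3)$, identity \eqref{P} extends to all $\et\in H(\Omega'\cap B_R)$ with $R<\infty$.

If $\ww_j\rightharpoonup\ww$ in $H(\R^3)$, then by the theorems of Sobolev and Rellich
\begin{equation}\label{wc}
\ww_j\times\curl\ww_j\rightharpoonup\ww\times\curl\ww\quad\text{in }L^{3/2}(\R^3).
\end{equation}
Consequently $\N(\ww_j)\rightharpoonup\N(\ww)$ in $L^{3/2}(B_R)$ for $R<\infty$.

For $\lambda\in[0,1]$, we call $\ww\in H(\Omega')$ a \emph{$\lambda$-solution in $\Omega'$} if it satisfies \eqref{P} and the energy inequality
\begin{equation}\label{EI}
\nu\int|\curl\ww|^2dx+\lambda\int\A\cdot(\ww\times\curl\ww)\,dx\le\lambda\langle\F,\ww\rangle .
\end{equation}
If $\Omega'$ is bounded, \eqref{EI} follows from \eqref{P}, with equality. Indeed, take $\et=\ww$ and use \eqref{Nw}. The term with $\uu_0$ drops out, because $\ww\times\curl\ww=\frac12\nabla|\ww|^2-\dv(\ww\otimes\ww)$ has zero integral.

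\begin{lem}\label{LS}
Let $\Omega$, $\A$, $\ff$ be invariant under one of the three symmetry groups of the Introduction, and let $J>0$. Suppose that there are arbitrarily large $R$ for which no invariant $\lambda$-solution in $\Omega\cap B_R$, $0\le\lambda\le1$, has $\|\nabla\ww\|_2=J$. Then \eqref{NS} has an invariant weak solution with $\|\nabla\ww\|_2\le J$, and it satisfies \eqref{EI} with $\lambda=1$.
\end{lem}

\begin{proof}
In $H(\Omega\cap B_R)$, identity \eqref{P} takes the form $\ww=\lambda T\ww$ by the Riesz theorem. This space is compactly embedded in $L^3(B_R)$. By the weak continuity of $\N$, the map $T$ is therefore continuous and compact. It commutes with the group, so it preserves the subspace of invariant fields. For $R$ as in the hypothesis, the homotopy invariance of the Leray--Schauder degree gives a fixed point of $T$ in the ball of radius $J$ of this subspace.

Let $R\to\infty$ and take a weak limit in $H(\Omega)$. By \eqref{wc} and lower semicontinuity, the limit satisfies \eqref{P} and \eqref{EI} with $\lambda=1$ and $\Omega'=\Omega$.
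\end{proof}

\begin{lem}\label{seq}
If Theorem \ref{T1} or Theorem \ref{T2} fails, then the following situation occurs.

\smallskip\noindent{\rm(NS)} There are an axially symmetric open set $\Omega$, open sets $\Omega_k$, and $\lambda_k$-solutions $\ww_k$ in $\Omega_k$ with data $\A_k$, $\uu_{0k}$, $\F_k$, such that:
\begin{enumerate}
\item[(a)] every compact subset of $\Omega$ lies in $\Omega_k$ for large $k$;
\item[(b)] $\A_k$ is bounded in $W^{1,2}(\R^3)$, $\A_k\to\A$ in $L^3(\R^3)$, $\uu_{0k}\to\uu_0$, and $\lambda_k\to\lambda$;
\item[(c)] $J_k:=\|\nabla\ww_k\|_2\to\infty$ and $\|\F_k\|_{H^*(\Omega_k)}/J_k\to0$;
\item[(d)] $\vv_k:=\ww_k/J_k\rightharpoonup\vv$ in $H(\R^3)$, and $\vv\in D_0^{1,2}(\Omega)$;
\item[(e)] $\ww_k-\overline\ww_k\to0$ in $L^3_{\rm loc}(\R^3)$.
\end{enumerate}
\end{lem}

\begin{proof}
We pass to subsequences without comment.

\emph{Suppose that Theorem \ref{T1} fails} for some $\nu,\Omega,\A,\uu_0$. Then for each $k$ there are a force $\ff_k$, a radius $R_k\in[k,\infty]$, and an axially symmetric $\lambda_k$-solution $\ww_k$ in $\Omega_k=\Omega\cap B_{R_k}$ with $J_k\ge k(1+\|\ff_k\|_*)$. Indeed, suppose this were impossible for some $k$. Lemma \ref{LS} with $J=k(1+\|\ff\|_*)$ would then give both existence assertions, and the case $R=\infty$ would give the last assertion. Now (c) follows from \eqref{F}, and the other properties are immediate.

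\emph{Suppose that Theorem \ref{T2} fails} for some $\nu,M$. Then it fails with $C=k^4+M$ for each $k$. So there are $m_k$-symmetric data $\Omega^k,\A_k,\uu_{0k},\ff_k$ satisfying \eqref{A}, \eqref{Hardy} and \eqref{size}, with $m_k\ge k^4(1+\|\ff_k\|_*)^2$, for which no $m_k$-symmetric weak solution has
\[
\|\nabla\ww\|_2\le J_k:=k(1+\|\ff_k\|_*).
\]
By Lemma \ref{LS}, for some $R_k\ge k$ there is an $m_k$-symmetric $\lambda_k$-solution $\ww_k$ in $\Omega_k=\Omega^k\cap B_{R_k}$ with $\|\nabla\ww_k\|_2=J_k$. Property (b) follows from \eqref{size} and Rellich's theorem, and (c) follows from \eqref{F}. Since $J_km_k^{-1/2}\le1/k$, Lemma \ref{aver} gives (e).

By Blaschke's selection theorem, the compact sets $K_k=\R^3\setminus\Omega^k$ converge in the Hausdorff distance to a compact set $K$. Every angle is a limit of multiples of $2\pi/m_k$, so $K$ is axially symmetric. Put $\Omega=\R^3\setminus K$. Then (a) holds.

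It remains to show that the weak limit $\vv$ belongs to $D_0^{1,2}(\Omega)$. The functions $d_k=\dist(\cdot,K_k)$ converge uniformly to $d=\dist(\cdot,K)$. By \eqref{Hardy},
\[
\int|\vv_k|^2(d_k+\varepsilon)^{-2}dx\le M\qquad\text{for every }\varepsilon>0 .
\]
Let $k\to\infty$ and then $\varepsilon\to0$. We find that $\vv=0$ almost everywhere on $K$ and that $\vv/d\in L^2(\Omega)$. Put $\zeta_\varepsilon=\min\{(d/\varepsilon-1)_+,1\}$. Then $\zeta_\varepsilon\vv\in D_0^{1,2}(\Omega)$, and
\[
\|\nabla(\vv-\zeta_\varepsilon\vv)\|_2^2\le c\int_{\{0<d<2\varepsilon\}}\big(|\nabla\vv|^2+|\vv|^2d^{-2}\big)dx\to0 .
\]
This proves (d).
\end{proof}

\begin{lem}\label{limit}
Assume {\rm(NS)} and put $\bb=\vv\times\curl\vv\in L^{3/2}(\R^3)$. Then
\begin{equation}\label{nonzero}
\nu+\lambda\int\A\cdot\bb\,dx\le0,
\end{equation}
and the following condition holds.

\smallskip\noindent{\rm(E)} The open set $\Omega$ and the field $\vv\in H(\R^3)\cap D_0^{1,2}(\Omega)$ are axially symmetric, and $\int\bb\cdot\et\,dx=0$ for all $\et\in J_0^\infty(\Omega)$.
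\end{lem}

\begin{proof}
We have $\overline\vv_k\rightharpoonup\overline\vv$, so (e) gives $\vv=\overline\vv$. Divide \eqref{EI} by $J_k^2$ and use (b), (c) and \eqref{wc}. This gives \eqref{nonzero}, and in particular $\lambda>0$. By (a), a fixed $\et\in J_0^\infty(\Omega)$ is admissible in \eqref{P} for large $k$. Dividing by $J_k^2$, we obtain $\lambda\int\bb\cdot\et\,dx=0$ in the limit.
\end{proof}

\section{The Euler equations}\label{sEuler}

Throughout this section we assume (E), which says that $\vv$ is a weak solution of the Euler equations in $\Omega$. Let $\psi$ be the stream function of $\vv$, let $\Sigma$ be the set from Lemma \ref{levels}, and put $Z=\psi^{-1}(\Sigma)$. Then $\nabla\psi\ne0$ outside $Z$, while $\nabla\psi=0$ almost everywhere on $Z$ by \eqref{coarea}.

For plane vectors write $\X\wedge\Y=X_rY_z-X_zY_r$. We call a plane field $\X$ \emph{closed} in an open set $O\subset P_+$ if $\int\X\wedge\nabla\varphi\,dr\,dz=0$ for all $\varphi\in C_0^1(O)$.

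Put $q=rv_\vartheta$ and $\omega_\vartheta=\partial_zv_r-\partial_rv_z$. Computing in cylindrical coordinates and using \eqref{psi}, we get
\begin{equation}\label{b}
(b_r,b_z)=\frac{q\nabla q}{r^2}-\frac{\omega_\vartheta}{r}\nabla\psi,\qquad
b_\vartheta=-\frac{\nabla\psi\wedge\nabla q}{r^2}.
\end{equation}
Take $\et=\varphi\,\mathbf e_\vartheta$ in (E), with $\varphi\in C_0^\infty(\D)$. This gives $b_\vartheta=0$ in $\D$, and hence almost everywhere in $P_+$, since $\vv=0$ outside $\D$. So we may regard $\bb$ as a plane field. The choice $\et=r^{-1}(-\partial_z\varphi\,\mathbf e_r+\partial_r\varphi\,\mathbf e_z)$ shows that it is closed in $\D$. Thus
\begin{equation}\label{plane}
\nabla q\wedge\nabla\psi=\bb\wedge\nabla\psi=0\ \text{ a.e. in }P_+,\qquad\bb\text{ is closed in }\D .
\end{equation}

We now define the weights. Let $V\Subset\D$ be open, and let $\chi$ be a continuous function on $\R$ with compact support such that
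\begin{equation}\label{adm}
\supp\chi\cap\psi(\partial V)=\emptyset .
\end{equation}
The field $1_V\chi(\psi)\nabla\psi$ is a gradient in $V$ and vanishes outside a compact subset of $V$. Hence it is a gradient in the whole plane:
\begin{equation}\label{elem}
\nabla\phi=1_V\,\chi(\psi)\nabla\psi .
\end{equation}
We normalize $\phi$ to vanish outside a closed rectangle $Q$ with $V\subset Q\subset P_+$. Let $\mathcal E$ be the linear space of finite sums of such functions $\phi$. Regarded as axially symmetric functions, its elements belong to $W^{1,6}(\R^3)$ and have compact support.

The aim of this section is the following form of Bernoulli's law.

\begin{theo}\label{Bern}
Assume {\rm(E)}. There are axially symmetric Borel sets $E_1\subset E_2\subset\cdots$ such that $\bb=0$ almost everywhere outside $\bigcup E_n$, and each field $1_{E_n}\bb$ belongs to the closure of $\{\nabla\phi:\phi\in\mathcal E\}$ in $L^3(\R^3)\cap L^{3/2}(\R^3)$. In particular,
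\[
1_{E_n}\bb=\nabla\Phi_n,\qquad\bb=\nabla\Phi,\qquad\Phi_n\to\Phi\ \text{ in }D_0^{1,3/2}(\R^3).
\]
\end{theo}

The function $\Phi$ is the total head pressure of the limit flow. We first prove three lemmas.

\begin{lem}\label{mult}
Let $\X\in L^{3/2}_{\rm loc}(O)$ be closed in $O$, and let $\X\wedge\nabla\psi=0$ almost everywhere. Then $\chi(\psi)\X$ is closed in $O$ for every bounded Borel function $\chi$.
\end{lem}

\begin{proof}
Fix $\varphi\in C_0^1(O)$. For $\chi\in C^1(\R)$, the function $\chi(\psi)\varphi$ lies in $W^{1,3}$ and has compact support in $O$. It is therefore an admissible test function, and we obtain $\int\chi(\psi)\,\X\wedge\nabla\varphi\,dr\,dz=0$. This means that the image under $\psi$ of the finite signed measure $\X\wedge\nabla\varphi\,dr\,dz$ is zero. So the same identity holds for bounded Borel $\chi$.
\end{proof}

\begin{lem}\label{beta}
There is a Borel function $\beta:P_+\to\R$ such that $\bb=\beta\nabla\psi$ almost everywhere.
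\end{lem}

\begin{proof}
By \eqref{plane} it suffices to show that $\bb=0$ almost everywhere on $Z$. Put $\X=1_Z\,q\nabla q$. By \eqref{b}, $1_Z\bb=r^{-2}\X$. Apply Lemma \ref{mult} with $\chi=1_\Sigma$ to the fields $\nabla(q^2/2)$ and $\bb$. It shows that $\X$ is closed in $P_+$ and that $r^{-2}\X$ is closed in $\D$. Hence, for $\varphi\in C_0^1(\D)$,
\[
0=\int\X\wedge\nabla(r^{-2}\varphi)\,dr\,dz=2\int r^{-3}X_z\,\varphi\,dr\,dz .
\]
So $X_z=0$ almost everywhere in $\D$. The same holds in $P_+\setminus\D$, where $q=0$. Since $\X$ is closed in $P_+$, it follows that $X_r$ does not depend on $z$. But $r^{-2}|\X|\le|\bb|\in L^{3/2}(\R^3)$, and therefore $\X=0$.
\end{proof}

\begin{lem}\label{const}
For almost every $s$, on each component $\gamma$ of $\psi^{-1}(s)$ the function $\beta$ is $\Ha$-almost everywhere equal to a constant $\beta(\gamma)$. If $\gamma$ is unbounded, then $\beta(\gamma)=0$.
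\end{lem}

\begin{proof}
For $s\notin\Sigma$, the vector $\boldsymbol\tau=(-\partial_z\psi,\partial_r\psi)/|\nabla\psi|$ is a unit tangent to $\psi^{-1}(s)$ at each of its points. By Lemma \ref{mult} and \eqref{coarea},
\[
\int_\R\chi(s)\,ds\int_{\psi^{-1}(s)}\beta\,\boldsymbol\tau\cdot\nabla\varphi\,d\Ha=0
\]
for all $\varphi\in C_0^1(\D)$ and all bounded Borel $\chi$. By \eqref{coarea} again, $\beta$ is locally integrable on almost every level set. Using a countable dense family of functions $\varphi$, we conclude that for almost every $s$ the inner integral vanishes for all $\varphi\in C_0^1(\D)$.

Fix such an $s\notin\Sigma$, a component $\gamma$, and a continuous unit tangent $\mathbf t$ on $\gamma$. Near each point of $\gamma$, the level set is a $C^1$-graph contained in $\D$. So the function $\beta\,\boldsymbol\tau\cdot\mathbf t$ has zero distributional derivative along $\gamma$, and it is almost everywhere constant. The same argument with $\nabla\psi$ in place of $\bb$ shows that the sign $\boldsymbol\tau\cdot\mathbf t$ is almost everywhere constant on $\gamma$, for almost every $s$. This proves the first assertion.

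For $\varepsilon>0$ and $|x|=(r^2+z^2)^{1/2}$, H\"older's inequality gives
\[
\int_{\{r>\varepsilon\}}\frac{|\bb|}{|x|}\,dr\,dz\le\Big(\int_{P_+}|\bb|^{3/2}r\,dr\,dz\Big)^{2/3}\Big(\int_{\{r>\varepsilon\}}\frac{dr\,dz}{r^2|x|^3}\Big)^{1/3}<\infty .
\]
Every nonzero level set lies in some half-plane $\{r>\varepsilon\}$ by \eqref{psi}. So \eqref{coarea} yields $\int_{\psi^{-1}(s)}|\beta|\,|x|^{-1}d\Ha<\infty$ for almost every $s$. On an unbounded connected curve $\gamma$ we have $\int_\gamma|x|^{-1}d\Ha=\infty$, and the second assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Bern}]
\textsc{Step 1.} Let $V_1,V_2,\dots$ be all finite unions of open discs that have rational centers and radii and closures in $\D$. For $s\notin\Sigma$ and each cycle $\gamma\subset\psi^{-1}(s)$, Lemma \ref{levels} gives an index $i$ such that
\begin{equation}\label{isol}
V_i\cap\psi^{-1}(s)=\gamma,\qquad s\notin\psi(\partial V_i).
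\end{equation}
Put
\[
W_i=\{x\in V_i:\psi(x)\notin\psi(\partial V_i)\},\qquad E_n=\{|\beta|\le n\}\cap(W_1\cup\dots\cup W_n).
\]
A component of a level set that meets $W_i$ cannot meet $\partial V_i$, so it lies in $W_i$. By Lemma \ref{const}, for almost every $s$ the set $E_n\cap\psi^{-1}(s)$ is therefore a finite union of cycles, up to an $\Ha$-null set.

By \eqref{isol}, for $s\notin\Sigma$ the set $\bigcup E_n=\bigcup W_i$ contains all cycles of $\psi^{-1}(s)$. On the other components $\beta$ vanishes, for almost every $s$. By \eqref{coarea}, $\bb=0$ almost everywhere outside $\bigcup E_n$. Finally, $E_n\Subset P_+$ and $|\bb|\le n|\nabla\psi|$ on $E_n$, so $1_{E_n}\bb\in L^3\cap L^{3/2}$.

\textsc{Step 2.} Consider the space of plane fields in $L^3\cap L^{3/2}$ with respect to the measure $r\,dr\,dz$. Take a continuous linear functional on it that vanishes on $\{\nabla\phi:\phi\in\mathcal E\}$. It has the form $\X\mapsto\int\Y\cdot\X\,dr\,dz$ with a Borel field $\Y\in L^{3/2}_{\rm loc}(P_+)$. Put $y=\Y\cdot\nabla\psi/|\nabla\psi|$ outside $Z$ and $y=0$ on $Z$. By \eqref{elem} and \eqref{coarea},
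\[
\int_\R\chi(s)\,ds\int_{V_i\cap\psi^{-1}(s)}y\,d\Ha=0
\]
for every $i$ and every continuous $\chi$ with compact support in $\R\setminus\psi(\partial V_i)$. So the inner integral is zero for almost every $s\notin\psi(\partial V_i)$. There are only countably many $V_i$. Hence \eqref{isol} shows that, for almost every $s$, we have $\int_\gamma y\,d\Ha=0$ for all cycles $\gamma\subset\psi^{-1}(s)$. Since $\beta$ is constant on these cycles, Step 1 gives
\[
\int_{E_n}\Y\cdot\bb\,dr\,dz=\int_\R ds\int_{E_n\cap\psi^{-1}(s)}\beta\,y\,d\Ha=0 .
\]
By the Hahn--Banach theorem, $1_{E_n}\bb$ lies in the required closure.

The last assertion follows because $\mathcal E\subset D_0^{1,3/2}(\R^3)$ and $1_{E_n}\bb\to\bb$ in $L^{3/2}(\R^3)$.
\end{proof}

\section{Reaching a contradiction}\label{sContr}

We now assume (NS), so that (E) and \eqref{nonzero} hold. We shall show that $\bb=0$. Formally, the idea is to multiply the equations by $g(\Phi)\ww_k$, where $g\ge0$ is increasing. The viscous term then produces two nonnegative integrals, and the convective term contributes only an expression linear in $\uu_0+\A$. To make this rigorous, we first use a function $\phi\in\mathcal E$ in place of $\Phi$, since such a function can be transferred to the streamlines of $\overline\ww_k$.

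\subsection{A weighted energy inequality}

\begin{lem}\label{weighted}
Let $g\in C^1(\R)$ be nonnegative, with $g$ and $g'$ bounded. Then for every $\phi\in\mathcal E$
\begin{equation}\label{WE}
\int\Big(\nu g'(\phi)\nabla\phi+\lambda g(\phi)\A+\lambda\big(g(\phi)-g(0)\big)\uu_0\Big)\cdot\bb\,dx\le0 .
\end{equation}
\end{lem}

\begin{proof}
\textsc{Step 1.} Write $\nabla\phi=\sum_{i=1}^l1_{U_i}\chi_i(\psi)\nabla\psi$, where $U_i\Subset\D$ and each pair $(U_i,\chi_i)$ satisfies \eqref{adm}. Let $K\subset\Omega$ be the compact set obtained by rotating $\bigcup\overline U_i$ about the axis.

Let $\psi_k$ be the stream function of $\overline\vv_k$. Since $\overline\vv_k\rightharpoonup\vv$, we may use \eqref{psiconv}. It shows that \eqref{adm} holds with $\psi_k$ in place of $\psi$ for large $k$. So there are axially symmetric functions $\phi_k$, supported in a fixed ball, with
\[
\nabla\phi_k=\sum_{i=1}^l1_{U_i}\chi_i(\psi_k)\nabla\psi_k .
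\]
By \eqref{psiconv}, $\phi_k\to\phi$ in $W^{1,6}(\R^3)$, and hence uniformly. Put $\theta_k=g(\phi_k)-g(0)$. These functions are supported in the same ball, and
\begin{equation}\label{theta}
\theta_k\to g(\phi)-g(0)\ \text{ in }W^{1,6}(\R^3),\qquad\supp\nabla\theta_k\subset K,\qquad\overline\ww_k\cdot\nabla\theta_k=0 .
\end{equation}
The last equality holds because $\overline\vv_k\cdot\nabla\psi_k=0$ by \eqref{psi}.

\textsc{Step 2.} By (a), Lemma \ref{corr} applies with $\Omega'=\Omega_k$ for large $k$. It gives fields $\xx_k$, supported in a fixed compact set $K'$, such that $\et_k=\theta_k\ww_k-\xx_k$ is admissible in \eqref{P}. By \eqref{theta} and (e),
\[
\|\nabla\xx_k\|_2\le c\,\|\nabla\theta_k\|_6\,\|\ww_k-\overline\ww_k\|_{L^3(K)}\to0 .
\]
By (b), the norm of $\N(\ww_k)$ in $L^{3/2}(K')$ is $O(J_k^2)$. So the integrals in \eqref{P} that contain $\xx_k$ are $o(J_k^2)$. Also $\|\nabla\et_k\|_2=O(J_k)$, and therefore $\langle\F_k,\et_k\rangle=o(J_k^2)$ by (c).

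Put $\om_k=\curl\ww_k$ and $\bb_k=\vv_k\times\curl\vv_k$. Then
\[
\om_k\cdot\curl(\theta_k\ww_k)=\theta_k|\om_k|^2+J_k^2\,\nabla\theta_k\cdot\bb_k .
\]
Together with \eqref{Nw}, this turns \eqref{P} into
\[
\nu\int\theta_k|\om_k|^2dx+J_k^2\int\big(\nu\nabla\theta_k+\lambda_k\theta_k(\uu_{0k}+\A_k)\big)\cdot\bb_k\,dx=o(J_k^2).
\]

\textsc{Step 3.} Add the energy inequality \eqref{EI} multiplied by $g(0)\ge0$, and divide by $J_k^2$. We obtain
\[
\frac\nu{J_k^2}\int g(\phi_k)|\om_k|^2dx+\int\big(\nu\nabla\theta_k+\lambda_kg(\phi_k)\A_k+\lambda_k\theta_k\uu_{0k}\big)\cdot\bb_k\,dx\le o(1).
\]
The first term is nonnegative. In the second, the field in brackets converges strongly in $L^3(\R^3)$ by \eqref{theta} and (b), while $\bb_k\rightharpoonup\bb$ in $L^{3/2}(\R^3)$ by \eqref{wc}. This proves \eqref{WE}.
\end{proof}

\subsection{An inequality for the total head pressure}

\begin{lem}\label{keylem}
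The function $\Phi$ of Theorem \ref{Bern} satisfies, for all real $s<t$,
\begin{equation}\label{key}
\nu\int_{\{s<\Phi<t\}}|\nabla\Phi|^2dx\le(t-s)\int_{\{\Phi>s\}}|\A|\,|\nabla\Phi|\,dx .
\end{equation}
\end{lem}

\begin{proof}
Let $g$ be as in Lemma \ref{weighted}, with $g'\ge0$. Fix $n$. By Theorem \ref{Bern} there are $\phi^j\in\mathcal E$ with $\nabla\phi^j\to1_{E_n}\bb$ in $L^3\cap L^{3/2}$. Then $\phi^j\to\Phi_n$ in $L^3$, and we may assume that the convergence holds almost everywhere. So the field in brackets in \eqref{WE} converges in $L^3(\R^3)$, and
\[
\nu\int_{E_n}g'(\Phi_n)|\bb|^2dx+\lambda\int\Big(g(\Phi_n)\A+\big(g(\Phi_n)-g(0)\big)\uu_0\Big)\cdot\bb\,dx\le0 .
\]
Now let $n\to\infty$ along a subsequence for which $\Phi_n\to\Phi$ in $L^3$ and almost everywhere. Fatou's lemma applies to the first integral, and the second one converges. Moreover,
\[
\int\big(g(\Phi)-g(0)\big)\,\uu_0\cdot\nabla\Phi\,dx=0 ,
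\]
because this expression is continuous on $D_0^{1,3/2}(\R^3)$ and vanishes on $C_0^\infty(\R^3)$. Since $\lambda\le1$, we arrive at
\[
\nu\int g'(\Phi)|\nabla\Phi|^2dx\le\int g(\Phi)\,|\A|\,|\nabla\Phi|\,dx .
\]
Take $g(\sigma)=\int_{-\infty}^\sigma\chi$, where $\chi$ is continuous and $0\le\chi\le1_{(s,t)}$. Then $g\le(t-s)1_{(s,\infty)}$. Letting $\chi$ increase to $1_{(s,t)}$ gives \eqref{key}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
If either theorem fails, then (NS) holds by Lemma \ref{seq}. By (b), $\A\in W^{1,2}(\R^3)\subset L^2\cap L^6$. Lemma \ref{keylem} allows us to apply Lemma \ref{real} below with $\kappa=|\A|/\nu$. Hence $\Phi=0$, and so $\bb=0$. Then \eqref{nonzero} reads $\nu\le0$, which is a contradiction.
\end{proof}

\section{Appendix: a lemma from real analysis}

The next lemma is a weak maximum principle. Its proof combines the classical argument for equations with a drift (cf.\ \cite[Theorems 8.1 and 10.7]{GT}) with the truncation estimate of \cite{BBG}.

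\begin{lem}\label{real}
Let $\Phi\in D_0^{1,3/2}(\R^3)$ and $0\le\kappa\in L^2(\R^3)\cap L^6(\R^3)$. Suppose that
\begin{equation}\label{hyp}
\int_{\{s<\Phi<t\}}|\nabla\Phi|^2dx\le(t-s)\int_{\{\Phi>s\}}\kappa\,|\nabla\Phi|\,dx\qquad\text{for all }s<t .
\end{equation}
Then $\Phi=0$.
\end{lem}

\begin{proof}
The right-hand side of \eqref{hyp} is finite, because $\kappa\in L^3$. We use two standard facts: $\nabla\Phi=0$ almost everywhere on each level set of $\Phi$, and $\|\zeta\|_6\le c\|\nabla\zeta\|_2$ whenever $\zeta\in L^3$ and $\nabla\zeta\in L^2$. Below, $c$ denotes absolute constants and $|S|$ is the volume of $S$.

\textsc{Step 1.} We show that $\Phi\le0$. Suppose that $\Phi^*=\operatorname{ess\,sup}\Phi\in(0,\infty]$. For $0<s<\Phi^*$ put
\[
\varphi=(\Phi-s)_+,\qquad S=\{s<\Phi<\Phi^*\},\qquad\mu=\int\kappa\,|\nabla\varphi|\,dx .
\]
By \eqref{hyp}, $\|\nabla\min\{\varphi,h\}\|_2^2\le h\mu$ for all $h>0$. Sobolev's inequality then gives $|\{\varphi\ge h\}|\le c(\mu/h)^3$. In particular $\mu>0$, since $\varphi\not\equiv0$. For $\tau>0$, the choice $h=(\mu\tau)^{1/2}$ yields
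\[
|\{|\nabla\varphi|>\tau\}|\le c(\mu/h)^3+h\mu/\tau^2\le c(\mu/\tau)^{3/2}.
\]
Also $\nabla\varphi=0$ almost everywhere outside $S$, and $|S|<\infty$ because $\Phi\in L^3$. Hence
\[
\int|\nabla\varphi|^{6/5}dx\le\frac65\int_0^\infty\tau^{1/5}\min\big\{|S|,\,c(\mu/\tau)^{3/2}\big\}\,d\tau\le c\,\mu^{6/5}|S|^{1/5}.
\]
By H\"older's inequality, $\mu\le c\,\|\kappa\|_6\,\mu\,|S|^{1/6}$, that is, $1\le c\,\|\kappa\|_6|S|^{1/6}$. But $|S|\to0$ as $s\uparrow\Phi^*$, which is a contradiction.

\textsc{Step 2.} For $\delta>0$ put $S_\delta=\{-\delta<\Phi<0\}$. Apply \eqref{hyp} with $s=-\delta$ and $t=0$. Since $\Phi\le0$, we get
\[
\|\nabla\Phi\|^2_{L^2(S_\delta)}\le\delta\,\|\kappa\|_{L^2(S_\delta)}\|\nabla\Phi\|_{L^2(S_\delta)},
\]
and the left-hand side is finite. So the function $\zeta=\min\{-\Phi/\delta,1\}$ satisfies $\|\nabla\zeta\|_2\le\|\kappa\|_{L^2(S_\delta)}$. By Sobolev's inequality,
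\[
|\{\Phi\le-\delta\}|^{1/6}\le c\,\|\kappa\|_{L^2(S_\delta)} .
\]
As $\delta\to0$, the sets $S_\delta$ decrease to the empty set, so the right-hand side tends to zero. Hence $|\{\Phi<0\}|=0$.
\end{proof}

\end{document}
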